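\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\p{\partial}
\newcommand\R{\mathbb{R}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cF{\mathcal{F}}
\newcommand\cD{\mathcal{D}}
\newcommand\cM{\mathcal{M}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cB{\mathcal{B}}
\newcommand\cL{\mathcal{L}}
\newcommand\bH{\mathbf{H}}
\newcommand\bL{\mathbf{L}}
\newcommand\bV{\mathbf{V}}
\newcommand\bR{\mathbf{R}}
\newcommand\Id{\mathrm{Id}}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\title[Global controllability of a fluid-solid system]{Global exact controllability of a fluid-solid system in arbitrary time, by the deformation of the self-propelled solid}
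\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a self-propelled deformable solid in a viscous incompressible fluid, inside a bounded domain of dimension 2 or 3. Court proved that small initial velocities can be stabilized exponentially by deforming the solid. We prove that initial velocities of any size can be brought exactly to zero, in any positive time and along a strong solution. The final position, orientation and shape of the solid can also be prescribed. In the proof the solid spreads through the container while hardly disturbing the fluid, drives the fluid as a porous medium would, and retracts. The constraints of self-propulsion are then met by a fixed point method in finite dimension.
\end{abstract}

\maketitle

\section{Introduction}
A solid occupies a domain $\cS(t)=X_{\cS}(\cS,t)$ in a container $\cO$, and a viscous fluid fills $\cF(t)=\cO\setminus\overline{\cS(t)}$. We study the system considered by Court in \cite{CourtI,CourtII}:
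\begin{align}
\p_t u-\nu\Delta u+(u\cdot\nabla)u+\nabla p&=0,\quad \dv u=0 &&\text{in }\cF(t),\label{ns}\\
u&=0&&\text{on }\p\cO,\label{wall}\\
u(X_{\cS}(y,t),t)&=\p_tX_{\cS}(y,t)&&\text{for }y\in\p\cS,\label{noslip}
\end{align}
\begin{equation}\label{newton}
Mh''=-\int_{\p\cS(t)}\sigma(u,p)n\dd\Gamma,\qquad
(I\omega)'=-\int_{\p\cS(t)}(x-h)\wedge\sigma(u,p)n\dd\Gamma,
\end{equation}
\begin{equation}\label{init}
u(\cdot,0)=u_0,\qquad h(0)=0,\qquad h'(0)=h_1,\qquad \omega(0)=\omega_0,
\end{equation}
where
\begin{equation}\label{split}
X_{\cS}(y,t)=h(t)+\bR(t)X^*(y,t),\qquad \bR'=\mathbb S(\omega)\bR,\qquad \bR(0)=\mathrm I_{\R^3}.
\end{equation}
Here $\mathbb S(\omega)x=\omega\wedge x$, the normal $n$ points out of the fluid, and $\sigma(u,p)=2\nu D(u)-p\,\mathrm I_{\R^3}$, with $D(u)$ the symmetric gradient. Initially the solid has a constant density $\rho_{\cS}>0$, and $\int_{\cS}y\dd y=0$. Its mass is $M=\rho_{\cS}|\cS|$ and its inertia matrix is
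\[
I(t)=\rho_{\cS}\int_{\cS}\Big(|X_{\cS}-h|^2\,\mathrm I_{\R^3}-(X_{\cS}-h)\otimes(X_{\cS}-h)\Big)\dd y .
\]
In dimension 2, $\omega$ and $I$ are scalars. We act on the system through the deformation $X^*$, which is subject at every time to four constraints:
\begin{description}
\item[H1] $X^*(\cdot,t)$ is a $C^1$-diffeomorphism of $\overline{\cS}$ onto its image.
\item[H2] The volume of $X^*(\cS,t)$ is $|\cS|$.
\item[H3] $\int_{\cS}X^*\dd y=0$.
\item[H4] $\int_{\cS}X^*\wedge\p_tX^*\dd y=0$.
\end{description}
The last two mean that the solid is self-propelled.

Throughout, $\cO$, $\cS$ and $\cF=\cO\setminus\overline{\cS}$ are bounded, connected and of class $C^\infty$, with $\overline{\cS}\subset\cO$. The data $(u_0,h_1,\omega_0)$ are called \emph{compatible} if $u_0\in\bH^1(\cF)$ is divergence-free, vanishes on $\p\cO$ and equals $h_1+\omega_0\wedge y$ on $\p\cS$.

\subsection{The main result and the methods}
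The main theorem of \cite{CourtII} states that, given $\lambda>0$, small enough data can be made to decay like $e^{-\lambda t}$. We remove the smallness assumption, we reach zero in any given time, and we control the final configuration.

We call \emph{target} a triple $(h_T,\bR_T,X_T^*)$, made of a vector, a rotation and a smooth mapping on $\overline{\cS}$ with $\det\nabla X_T^*=1$ and $\int_{\cS}X_T^*=0$, such that
\[
X_T=h_T+\bR_TX^*_T
\]
is an embedding of $\overline{\cS}$ in $\cO$ which is isotopic in $\cO$ to the inclusion. For instance $(0,\mathrm I_{\R^3},\Id)$ is always a target.

\begin{theorem}\label{main}
Let the dimension be 2 or 3. Let $T>0$, let $(u_0,h_1,\omega_0)$ be any compatible data, and let $(h_T,\bR_T,X_T^*)$ be any target. There exists a deformation $X^*$ satisfying {\bf H1}--{\bf H4} and
\[
\p_tX^*\in H^1(0,\infty;\bH^3(\cS)),\qquad X^*(\cdot,0)=\Id,\qquad \p_tX^*(\cdot,0)=0,
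\]
for which system \eqref{ns}--\eqref{split} has a global strong solution, without contact between the solid and $\p\cO$, such that for all $t\geq T$
\[
u(\cdot,t)=0,\quad h'(t)=0,\quad\omega(t)=0,\qquad h(t)=h_T,\quad\bR(t)=\bR_T,\quad X^*(\cdot,t)=X^*_T .
\]
\end{theorem}

In particular the conclusion of the main theorem of \cite{CourtII} holds for all compatible data, with one control for all $\lambda$. The isotopy condition is necessary. It is automatic when $\overline{\cS}$ is diffeomorphic to a ball, by the disc theorem. The condition $\det\nabla X_T^*=1$ says that the solid is homogeneous again at the end, and by \cite{DM} it restricts the final shape only through its volume. The control is in open loop. It is a very large deformation, even for small data, and we claim no bound on its size.

The method is the following. We first prescribe the motion of the solid and ignore Newton's laws. The solid sends many tiny balls of its own material across the container and then inflates them, which can be done with a velocity that is small in $\bH^1$. The fluid domain then has a very small Poincar\'e constant, so that the fluid follows the motion imposed on the solid. This allows us to stop the fluid and to carry the solid to its target. The balls are then brought back, and a local result removes the remaining velocity.

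Two difficulties arise. First, the balls trail thin filaments whose geometry we do not control. We therefore exclude blow-up by an estimate that does not involve the shape of the domain. Second, Newton's laws have to be restored. We obtain them approximately by choosing the stress on $\p\cO$, and then exactly by a small displacement of mass inside the solid.

Let us compare with other works. Strong solutions of \eqref{ns}--\eqref{split} are studied in \cite{SMSTT,CourtE}. For a rigid body and a force acting in the fluid, local null controllability is proved in \cite{IT,BO,BG}, and in \cite{Djebour} for slip conditions. For large data, the position and the velocity of a planar rigid body, but not the fluid, are controlled in \cite{GKS,Kolumban}. Swimmers are controlled in a potential flow in \cite{CM} and in a stationary Stokes flow in \cite{LM}. For a fluid alone, small-time global controllability is known with Navier conditions on the uncontrolled boundary \cite{CMS}, and in a rectangle with the no-slip condition and a small additional distributed force \cite{CMSZ}. We know of no earlier null controllability result for \eqref{ns}--\eqref{split}, even a local one. Theorem \ref{main} does not answer the question of J.-L.~Lions on a fixed control region, since our proof relies on the solid moving through the whole container.

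Several ingredients are borrowed. The Poincar\'e inequality among small holes is classical in homogenization \cite{Allaire}, and fixed perforated domains are used for Lagrangian controllability in \cite{HLS}. The fact that small sets can be moved at a small Sobolev cost underlies the vanishing of geodesic distances in \cite{MM,JM}. Our regularity estimate adapts the differentiated energy inequality of Kiselev and Ladyzhenskaya \cite{KL}. The local step combines the theorem of Chaves-Silva and Lebeau \cite{CL} with a time iteration in the spirit of \cite{LTT,Marbach}. A topological argument also turns approximate control of a body into exact control in \cite{GKS,Kolumban}.

\subsection{Plan}
Section \ref{secdef} fixes the notation and reformulates Newton's laws. Section \ref{secchange} recalls the theory of flows in a prescribed moving domain, and section \ref{seclocal} treats small velocities. The deformation that spreads the solid is built in section \ref{secspread}, and the trajectories to be followed in section \ref{secref}. They are combined in section \ref{secfix}, and the proof ends in section \ref{secconc}. Technical lemmas are proved in two appendices. We work in dimension 3 and give the changes for dimension 2 in section \ref{secconc}.

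\section{Definitions and notation}\label{secdef}
We write $d(x)=\dist(x,\p\cO)$, and $\|\cdot\|_m$ for the $L^m$ norm in space. The symbol $\p^k$ denotes all the derivatives of order $k$ in space and time. We fix a basis $\varrho_1,\dots,\varrho_6$ of the rigid fields $x\mapsto a_1+a_2\wedge x$, and concentric balls
\[
B_1\Subset B_2\Subset B_3\Subset B_4\Subset\cS .
\]

\subsection{Functional framework for the unknowns}
The space of divergence-free fields of $\bH^1_0(\Omega)$ is $\bV(\Omega)$. Elements of $\bH^1_0(\Omega)$ are extended by zero. As in \cite{CourtII}, a solution is \emph{strong} if $u$, $\nabla u$, $\nabla^2u$, $\p_tu$, $p$, $\nabla p$ are square integrable on the space-time fluid domain, and $h',\omega$ are of class $H^1$. Pressures are defined up to a function of time, and normalized by a zero mean. On a fixed domain we set
\[
\mathbb H_T=\big(L^2(0,T;\bH^2(\cF))\cap H^1(0,T;\bL^2(\cF))\big)\times L^2(0,T;H^1(\cF)/\R).
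\]

We use the Bogovski\u{\i} operator $\cB_\Omega$ of a smooth bounded connected domain $\Omega$, see \cite[section III.3]{Galdi}. It is a linear right inverse of the divergence, bounded from the functions of $W_0^{k,m}(\Omega)$ with zero mean to $\mathbf W_0^{k+1,m}(\Omega)$, for all $k\geq0$ and $1<m<\infty$. Hence it maps smooth functions on $\R^3$ with zero mean and support in $\overline\Omega$ to smooth fields with support in $\overline\Omega$.

\subsection{Functional framework for the control}
\begin{definition}
A \emph{motion} is a mapping $\Theta\in H^2(0,T;\bH^3(\cS))$ such that each $\Theta(\cdot,t)$ is a $C^1$ embedding of $\overline{\cS}$ in $\cO$ whose image has volume $|\cS|$. A \emph{flow driven by} $\Theta$ is a strong solution $(u,p)$ of \eqref{ns}--\eqref{noslip} with $X_{\cS}=\Theta$.
\end{definition}

With a motion $X_{\cS}=\Theta$ we associate $h$ and $\omega$ by
\begin{equation}\label{gauge}
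h=\frac1{|\cS|}\int_{\cS}\Theta\dd y,\qquad I\omega=\rho_{\cS}\int_{\cS}(\Theta-h)\wedge\p_t\Theta\dd y,
\end{equation}
and then $\bR=\bR[\Theta]$ and $X^*$ by \eqref{split}.

\subsection{The defect of self-propulsion}
The momentum $\cM[\Theta](t)\in\R^6$ of a motion has components $\cM_k[\Theta]=\rho_{\cS}\int_{\cS}\p_t\Theta\cdot\varrho_k(\Theta)\dd y$. For any pair $(u,p)$ defined on the corresponding fluid domain, solution or not, we define the \emph{defect} $\cD[\Theta,u,p](t)\in\R^6$ by
\begin{equation}\label{defect}
\cD_k(t)=\int_0^t\!\!\int_{\p\cO}\sigma(u,p)n\cdot\varrho_k\dd\Gamma\dd s-\Big[\int_{\cF(s)}u\cdot\varrho_k\dd x+\cM_k[\Theta](s)\Big]_{s=0}^{s=t}.
\end{equation}

\begin{lemma}\label{lemdefect}
Let $\Theta$ be a motion with $\Theta(y,0)=y$ and $\p_t\Theta(y,0)=h_1+\omega_0\wedge y$, and let $(u,p)$ be a flow driven by $\Theta$ and starting from $u_0$. Then $X^*\in H^2(0,T;\bH^3(\cS))$ satisfies {\bf H1}--{\bf H4}, $X^*(\cdot,0)=\Id$ and $\p_tX^*(\cdot,0)=0$. The defect lies in $H^1(0,T)$. If it vanishes identically, then \eqref{ns}--\eqref{split} hold.
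\end{lemma}

\begin{proof}
We have $h,\bR\in H^2$, $\omega\in H^1$, and $\p_t\Theta=h'+\omega\wedge(\Theta-h)+\bR\,\p_tX^*$. With \eqref{gauge} this gives {\bf H3}, {\bf H4} and the initial conditions. Since $\nabla\varrho_k$ is skew-symmetric, the transport formula gives
\[
\frac{\mathrm d}{\mathrm dt}\int_{\cF(t)}u\cdot\varrho_k=\int_{\p\cF(t)}\sigma n\cdot\varrho_k,
\qquad\text{so that}\qquad
\cD_k'=-\int_{\p\cS(t)}\sigma n\cdot\varrho_k-\cM_k' .
\]
The momentum against $a_1+a_2\wedge x$ is $a_1\cdot Mh'+a_2\cdot(I\omega+Mh\wedge h')$. Thus $\cD'=0$ is equivalent to \eqref{newton}.
\end{proof}

\section{Change of variables and change of unknowns}\label{secchange}
Let $\Lambda(\cdot,t)$ be diffeomorphisms of $\overline{\cO}$ which extend a motion and fix $\p\cO$ pointwise. We set
\[
U=u\circ\Lambda,\qquad\hat u=(\cof\nabla\Lambda)^TU,\qquad\hat p=p\circ\Lambda,\qquad \mathbf a=(\nabla\Lambda)^{-1}.
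\]
By the Piola identity, \eqref{ns}--\eqref{noslip} become
\begin{equation}\label{fixed}
\begin{gathered}
\p_t\hat u-\nu\Delta\hat u+\nabla\hat p=\mathcal N(\Lambda,\hat u,\hat p),\qquad\dv\hat u=0\quad\text{in }\cF,\\
\hat u=0\ \text{ on }\p\cO,\qquad\hat u=(\cof\nabla\Lambda)^T\p_t\Lambda\ \text{ on }\p\cS,
\end{gathered}
\end{equation}
where, with $U=(\det\nabla\Lambda)^{-1}\nabla\Lambda\,\hat u$,
\[
\mathcal N=\p_t(\hat u-U)-\nu\Delta\hat u+\nu\sum_{j,k,l}\mathbf a_{jk}\p_j(\mathbf a_{lk}\p_lU)-\nabla U\,\mathbf a\,(U-\p_t\Lambda)+(\mathrm I_{\R^3}-\mathbf a^T)\nabla\hat p .
\]
The space $H^2$ is an algebra and multiplies $H^1$ and $L^2$. Moreover
\begin{equation}\label{bilin}
\|(u\cdot\nabla)v\|_2+\|(v\cdot\nabla)u\|_2\leq C\|u\|_{\bH^1}\|v\|_{\bH^1}^{1/2}\|v\|_{\bH^2}^{1/2}.
\end{equation}
Hence $\mathcal N$ is a smooth mapping of $\Lambda\in C^2([0,T];\bH^3(\cO))$ and $(\hat u,\hat p)\in\mathbb H_T$, with values in $L^2(0,T;\bL^2(\cF))$. It vanishes together with its differential at $(\Id,0,0)$.

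The following facts are classical (see \cite{IW,Bock} for strong solutions in moving domains). We recall the argument.

\begin{proposition}\label{wp}
Let $\Theta$ be a $C^\infty$ motion on $[0,T]$. Let $u_0\in\bH^1(\cF(0))$ be divergence-free and satisfy \eqref{wall}--\eqref{noslip} at $t=0$. There is a unique maximal flow driven by $\Theta$ and starting from $u_0$. It is $C^\infty$ up to the boundary for $t>0$. It exists on $[0,T]$ if $\|u(t)\|_{\bH^1}$ stays bounded, which is always the case in dimension 2. If $\Theta$ depends smoothly on a finite-dimensional parameter and the flows exist on $[0,T]$, then $(\hat u,\hat p)\in\mathbb H_T$ depends continuously on this parameter.
\end{proposition}

\begin{proof}
Extend $\Theta$ to a smooth $\Lambda$. On a short interval starting at $t_0$, take $\cF(t_0)$ as reference domain. The part of $\mathcal N$ which is linear in $(\hat u,\hat p)$ then consists of terms of top order with small coefficients and of terms of lower order. So the linear problem inherits the maximal regularity of the Stokes system on this interval, and on $[0,T]$ by concatenation.

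By \eqref{bilin} and a contraction, there is a unique solution for a time bounded below in terms of the $\bH^1$ norm of the datum. By \eqref{bilin} again, the linearization at any solution is an isomorphism, and the implicit function theorem gives smooth dependence on parameters. Applied to the dilations $t\mapsto\kappa t$, as in \cite{Angenent}, this shows that $t^j\p_t^j(\hat u,\hat p)$ has the regularity of $(\hat u,\hat p)$ for all $j$. Smoothness in space follows from the regularity of the stationary Stokes system. In dimension 2, the $\bH^1$ bound follows from the energy inequality, the estimate $\|(u\cdot\nabla)u\|_2^2\leq C\|u\|_2\|u\|_{\bH^1}^2\|u\|_{\bH^2}$, maximal regularity and Gr\"onwall's lemma.
\end{proof}

\section{The linearized system and the case of small data}\label{seclocal}
In this section Newton's laws are not imposed. We stop a small flow by a motion that returns every point of the solid to its place. The result will be applied with $X_T(\cS)$ in the role of $\cS$.

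Fix a nonempty open set $B\Subset\cS$ and a compact neighborhood $\mathcal K\subset\cO\setminus\overline B$ of $\p\cS$. Let $\Xi$ be the Banach space of the $\xi\in C^2([0,1];\bH^3(\cO))$ which are supported in $\mathcal K$, have zero flux through $\p\cS$ at all times, and satisfy $\xi(0)=\p_t\xi(0)=0$. We denote by $\Sigma(u_1,F,b)\in\mathbb H_1$ the solution of the Stokes system in $\cF\times(0,1)$ with initial value $u_1\in\bV(\cF)$, source $F\in L^2(0,1;\bL^2)$, and boundary values $0$ on $\p\cO$ and $b$ on $\p\cS$. Here $b\in C^1([0,1];\bH^{3/2}(\p\cS))$ has zero flux and $b(0)=0$. The operator $\Sigma$ is linear and bounded.

\subsection{The linearized system}
We use \cite[Theorem 1.1]{CL}, which we state as follows. \emph{There is $C=C(\cO,B,\nu)$ such that, for every $\epsilon>0$ and $U_1\in\bV(\cO)$, some force $F$ supported in $B$, with $\|F\|_{L^2(B\times(0,\epsilon))}\leq Ce^{C/\epsilon}\|U_1\|_2$, drives the Stokes system in $\cO$ with the no-slip condition from $U_1$ to $0$ in time $\epsilon$.} We take the force of minimal norm, which is linear in $U_1$.

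\begin{lemma}\label{lemlin}
For $0<\vartheta\leq1$ there is a linear operator $\mathcal C_\vartheta:\bV(\cF)\to\Xi$, of norm at most $Ce^{C/\vartheta}$, such that $\xi=\mathcal C_\vartheta u_1$ has compact support in $(0,\vartheta)$ in time, and the velocity of $\Sigma(u_1,0,\p_t\xi)$ vanishes at time $\vartheta$.
\end{lemma}

\begin{proof}
We control a primitive in time of the solution. Let $A$ be the positive Stokes operator of $\cF$ and $\epsilon=\vartheta/5$. Let $\kappa\in C_c^\infty(0,\epsilon)$ be nonnegative, with integral $1$ and $|\kappa^{(j)}|\leq C_j\epsilon^{-1-j}$. Since $\int\kappa(s)e^{-sA}\dd s\geq e^{-\epsilon A}$, the spectral calculus defines
\[
U_0=-\Big(\int\kappa(s)e^{-sA}\dd s\Big)^{-1}e^{-\epsilon A}A^{-1}u_1,\qquad\|U_0\|_{\bH^1}\leq C\|u_1\|_2 .
\]
On $[\epsilon,3\epsilon]$ let $U(t)=e^{-(t-\epsilon)A}U_0$, extended by zero to $\cS$. On $[3\epsilon,4\epsilon]$ let $U$ be the controlled solution in $\cO$ given above, with force $F$. Set $U=0$ afterwards. Then $U$ solves the homogeneous Stokes equations in $\cF\times(\epsilon,\infty)$, and so does
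\[
W(t)=\int\kappa(s)U(t+s)\dd s .
\]
This function is smooth in time with values in $\bH^2(\cF)$, and it vanishes for $t\geq4\epsilon$. On $[\epsilon,2\epsilon]$ it equals $-A^{-1}e^{-tA}u_1$, and we extend it to $[0,\epsilon]$ by this formula. Thus $\p_tW$ is a Stokes solution going from $u_1$ to $0$.

On $\p\cS$, $W$ coincides with $\tilde W(t)=\int_{3\epsilon}^\infty\kappa(s-t)U(s)\dd s$. The latter takes its values in $\bV(\cO)$ and is supported in $[2\epsilon,4\epsilon]$. In $\cO\setminus\overline B$ it satisfies, for some pressure $\tilde p$,
\[
-\nu\Delta\tilde W+\nabla\tilde p=\kappa(3\epsilon-t)U(3\epsilon)-\p_t\tilde W .
\]
The right-hand side is bounded in $C^2([0,1];\bH^1(\cO))$ by $Ce^{C/\vartheta}\|u_1\|_2$. By interior regularity, $\tilde W$ satisfies the same bound in $C^2([0,1];\bH^3)$ near $\mathcal K$. We take for $\xi$ the product of $\tilde W$ with a cut-off function supported in $\mathcal K$ and equal to $1$ near $\p\cS$.
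\end{proof}

\subsection{The nonlinear system with small data}
\begin{proposition}\label{local}
Let $0<\tau\leq1$. There is a continuous mapping $u_1\mapsto(\Lambda,\hat u,\hat p)$, from a neighborhood of $0$ in $\bV(\cF)$ to $C^2([0,\tau];\bH^3(\cO))\times\mathbb H_\tau$, which sends $0$ to $(\Id,0,0)$ and has the following properties. The restriction of $\Lambda$ to $\cS$ is a motion, and $(u,p)$ is a flow driven by it, with $u(0)=u_1$ and $u(\tau)=0$. We have $\Lambda=\Id$ outside $\mathcal K$, and $(\Lambda,\p_t\Lambda)=(\Id,0)$ at $t=0$ and $t=\tau$.
\end{proposition}

\begin{proof}
Fix a smooth field $\mathbf n$ supported in $\mathcal K$, with nonzero flux through $\p\cS$. For $\xi$ small in $\bH^3$, the implicit function theorem gives a number $c(\xi)$, smooth in $\xi$, such that $c(0)=0$ and $\Id+\xi+c(\xi)\mathbf n$ preserves the volume of $\cS$. The differential of $c$ at $0$ vanishes on fields with zero flux. For $\xi$ small in $\Xi$ we set $\Lambda(\cdot,t)=\Id+\xi(t)+c(\xi(t))\mathbf n$. System \eqref{fixed} reads
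\[
(\hat u,\hat p)=\Sigma\big(u_1,\ \mathcal N(\Lambda,\hat u,\hat p),\ (\cof\nabla\Lambda)^T\p_t\Lambda\big).
\]
By the implicit function theorem it has a solution which is a smooth function of $(u_1,\xi)$ near $0$, with differential $\Sigma(u_1,0,\p_t\xi)$ at $0$. For $\xi=\mathcal C_\vartheta u_1$ we obtain $\hat u(\vartheta)\in\bV(\cF)$ and
\begin{equation}\label{quad}
\|(\hat u,\hat p)\|_{\mathbb H_1}\leq C_1(\|u_1\|_{\bH^1}+\|\xi\|_\Xi),\qquad
\|\hat u(\vartheta)\|_{\bH^1}\leq C_1(\|u_1\|_{\bH^1}+\|\xi\|_\Xi)^2 .
\end{equation}
The neighborhood of $0$ and the constant $C_1\geq1$ do not depend on $\vartheta$.

We repeat this step on consecutive intervals of lengths $\vartheta_j=\frac\tau3(\frac23)^j$, $j\geq0$, whose sum is $\tau$. Let $\epsilon_j$ be the $\bH^1$ norm of the velocity at the beginning of the $j$-th interval, and let $A_j=1+Ce^{C/\vartheta_j}$. Then \eqref{quad} gives
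\[
A_{j+1}\epsilon_{j+1}\leq C_1A_{j+1}(A_j\epsilon_j)^2 .
\]
Since $\sum_j2^{-j}\log(C_1A_j)<\infty$, we deduce $A_j\epsilon_j\leq(C_2\epsilon_0)^{2^j}$, with $C_2$ depending on $\tau$. For $\epsilon_0$ small, all the steps are therefore defined. Their concatenation lies in the stated spaces and has the stated final values. Each step is continuous in $u_1$ and the tails are uniformly small, which gives the continuity.
\end{proof}

\section{Construction of a deformation which spreads the solid}\label{secspread}
\subsection{Statement}
\begin{proposition}\label{spread}
There is a constant $C$ with the following property. Let $\delta>0$ be small and $\ell=\delta^{20}$. There is a smooth field $e(x,s)$ on $\overline{\cO}\times[0,1]$, vanishing on $\p\cO$ and on $B_1$, whose flow $E_s$, with $E_0=\Id$, satisfies for all $s$:
\begin{enumerate}
\item[(i)] $\det\nabla E_s=1$ on $\cF$, and $E_s(\overline{\cS})\subset\{d>\delta\}$.
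\item[(ii)] $\|e\|_\infty\leq C$, and $\|e\|_2+\|\p e\|_2+\|E_s-\Id\|_2+\|\p_sE_s\|_2\leq C\ell^{5/2}$.
\item[(iii)] $\|\p e\|_\infty+\|\p^2e\|_3\leq C\ell^{-9}$, and $\|\p^2e\|_2\leq C\ell^{-9}\ell^{5/2}$.
\item[(iv)] For all $\phi\in\bH^1_0(E_1(\cF))$,
\[
\|\phi\|_2\leq C\delta\|\nabla\phi\|_2,\qquad\int_{\cO}d(x)|\phi(x)|\dd x\leq C\delta^{5/2}\|\nabla\phi\|_2 .
\]
\end{enumerate}
\end{proposition}

We move balls of radius $r$ and then inflate them to a radius of order $a$, where
\[
r=\ell^8,\qquad a=\ell^{11/4}.
\]
We fix a smooth radial function $\chi$ with values in $[0,1]$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

\subsection{First step of the proof: transport}
Let $\Omega=\cO\setminus\overline{B_3}$ and $\Omega_\delta=\{x\in\Omega:\dist(x,\p\Omega)>2\delta\}$. Let $Q_1,\dots,Q_N$ be the cubes of a grid of side $\ell$ whose centers lie in $\Omega_\delta$. Then $N\leq C\ell^{-3}$. The cubes lie in $\Omega$ and cover $\{d>3\delta\}\setminus B_4$.

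Fix $y_0\in\cS\cap\Omega$. We join $y_0$ to the center of $Q_i$ by a smooth path $\gamma_i:[0,\frac12]\to\Omega_\delta$, constant near its ends, with $\|\gamma_i\|_{C^3}\leq C$. The bound is uniform, because a point near $\p\Omega$ is joined by a normal segment to a fixed compact part of the connected set $\Omega$, and this part is covered by finitely many balls.

We set $z_i=\gamma_i+o_i$, where the vectors $o_i\in B(0,\ell/4)$ are chosen one after the other so that
\[
|z_i(s)-z_j(s)|>4r\qquad\text{for all $s$ and all $j<i$.}
\]
The forbidden values of $o_i$ form the $4r$-neighborhoods of fewer than $N$ curves of bounded length. Their measure is at most $CNr^2\leq C\ell^{13}$, which is smaller than $|B(0,\ell/4)|$, so the choice is possible. For $s\in[0,\frac12]$ we define
\[
e(x,s)=\sum_i\curl\Big(\tfrac12\,\chi\Big(\frac{x-z_i(s)}r\Big)\,z_i'(s)\wedge(x-z_i(s))\Big).
\]
This field is divergence-free, its terms have disjoint supports, and it equals $z_i'$ on $B(z_i,r)$. For $k\leq2$ we have $|\p^ke|\leq Cr^{-k}$, on a support of measure at most $CNr^3$ at each time. Hence
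\[
\|e\|_2+\|\p e\|_2+r\|\p^2e\|_2\leq C(Nr)^{1/2}\leq C\ell^{5/2},\qquad
\|\p e\|_\infty+\|\p^2e\|_3\leq CN^{1/3}r^{-1}\leq C\ell^{-9}.
\]
The flow is the identity outside $\mathcal T=\bigcup_{i,s}B(z_i(s),2r)$. This set has measure at most $C\ell^{13}$ and lies in $\{d>3\delta/2\}\setminus B_3$. The balls $B(z_i(0),r)$ lie in $\cS$ and are moved by translation. Therefore, with $x_i=z_i(\frac12)$,
\begin{equation}\label{half}
E_{1/2}(\cS)\supset B_3\cup\bigcup_iB(x_i,r).
\end{equation}

\subsection{Second step of the proof: inflation}
Let $L=|\log\ell|$. For $s\in[\frac12,1]$ set $\alpha(s)=r(a/r)^{\theta(s)}$, where $\theta$ is a fixed smooth nondecreasing function, equal to $0$ near $\frac12$ and to $1$ near $1$. Then $|\alpha^{(k)}|\leq C_kL^k\alpha$. We set
\[
\Gamma_i(x,s)=\Big(\chi\Big(\frac{8(x-x_i)}\ell\Big)-\chi\Big(\frac{4(x-x_i)}{\alpha(s)}\Big)\Big)\frac{x-x_i}{|x-x_i|^3}.
\]
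This field is supported in $\{\alpha/4\leq|x-x_i|\leq\ell/4\}\subset Q_i$. Its divergence is the sum of a term supported in $\overline B(x_i,\alpha/2)$ and of a term $m_i$ coming from the first cut-off. The function $m_i$ does not depend on $s$, has integral $-4\pi$, and satisfies $\|m_i\|_{C^k}\leq C_k\ell^{-3-k}$. Fix $\psi\in C_c^\infty(B_2\setminus\overline{B_1})$ with integral $1$, and define
\[
b=-\cB_{\cO\setminus\overline{B_1}}\Big(\sum_im_i+4\pi N\psi\Big),\qquad
e=\alpha^2\alpha'\Big(\sum_i\Gamma_i+b\Big).
\]
The embedding of $W^{k+1,4}$ in $C^k$ gives $\|b\|_{C^k}\leq C_k\ell^{-3-k}$. In particular $\alpha^2\|b\|_\infty\leq1$ and $|e|\leq C\alpha'\leq CLa$. No point moves by more than $Ca$ during this step.

\smallskip\noindent\emph{Proof of (i).}
On the sphere $|x-x_i|=\alpha/2$ the radial component of $e$ is at least $3\alpha'$, while the radius grows at speed $\alpha'/2$. Taking $\alpha$ as time variable, we see that no trajectory enters $\overline B(x_i,\alpha/2)$ from outside. By \eqref{half}, the set $E_s(\cF)$ avoids these balls. It also avoids $B_2$, since the displacement is at most $Ca$. Thus $\dv e=0$ on $E_s(\cF)$. The inclusion in (i) holds because the first step keeps the solid in $\overline{\cS}\cup\mathcal T$, and $Ca<\delta/2$.

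\smallskip\noindent\emph{Proof of (ii) and (iii).}
For $k\leq2$ we have
\[
|\p^k(\alpha^2\alpha'b)|\leq CL^3a^3\ell^{-5}=CL^3\ell^{13/4},\qquad
|\p^k(\alpha^2\alpha'\Gamma_i)|\leq CL^3\alpha^3|x-x_i|^{-2-k}\,\mathbf 1_{|x-x_i|\geq\alpha/4}.
\]
The $\Gamma_i$ have disjoint supports and $\alpha\geq r$. It follows that $\|\p e\|_\infty+r\|\p^2e\|_\infty\leq CL^3$ and
\[
\|e\|_2+\|\p e\|_2+r\|\p^2e\|_2\leq CL^3\big((Na^3)^{1/2}+\ell^{13/4}\big)\leq CL^3\ell^{21/8}\leq C\ell^{5/2}.
\]
During both steps, $|E_s-\Id|+|\p_sE_s|$ is bounded by $C$ on $\mathcal T$ and by $CLa$ elsewhere. This gives the remaining bounds.

\smallskip\noindent\emph{Proof of (iv).}
The function $\phi$ vanishes on $B(x_i,a/2)\subset Q_i$. Let $\phi_i$ be its mean on $Q_i$. The scale-invariant Sobolev inequality gives
\[
a^{1/2}|\phi_i|\leq C\|\phi-\phi_i\|_{L^6(Q_i)}\leq C\|\nabla\phi\|_{L^2(Q_i)} .
\]
Hence $\|\phi\|^2_{L^2(Q_i)}\leq C(\ell^3/a)\|\nabla\phi\|^2_{L^2(Q_i)}$, and $\ell^3/a=\delta^5$. Next, a point of $\cF$ sent into $B_4$ has moved by at least $\dist(B_4,\cF)$. So $|E_1(\cF)\cap B_4|\leq C\ell^5$ by (i) and (ii), and H\"older's inequality gives $\|\phi\|_{L^2(B_4)}\leq C\ell^{5/3}\|\nabla\phi\|_2$. We conclude that
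\begin{equation}\label{bulk}
\|\phi\|_{L^2(\{d>3\delta\})}\leq C\delta^{5/2}\|\nabla\phi\|_2 .
\end{equation}
In the layer $\{d\leq3\delta\}$, the $L^2$ norm of $\phi$ is at most $C\delta\|\nabla\phi\|_2$, since $\phi=0$ on $\p\cO$, and the $L^2$ norm of $d$ is at most $C\delta^{3/2}$. This proves (iv). \qed

\section{Construction of reference trajectories}\label{secref}
We now build the trajectories that the system will follow. Nothing in this section depends on $\delta$. We fix two disjoint balls $B_0,B_0'\Subset B_1$.

\subsection{Absorbing the defect inside the solid}\label{secabs}
Fix a nonzero function $0\leq\chi_0\in C_c^\infty(B_0)$. For a motion $\Theta$ which is smooth on $\overline{B_0}\times[0,T]$, and for $q\in H^2(0,T;\R^6)$, we set
\[
\Theta\oplus q=\Theta+\chi_0\sum_jq_j\,\varrho_j(\Theta),\qquad
\cQ(q)=\cM[\Theta\oplus q]-\cM[\Theta]=\mathbb A(t,q)q'+\mathbf b(t,q).
\]
The coefficients $\mathbb A$ and $\mathbf b$ are smooth, and depend only on the restriction of $\Theta$ to $B_0$. We have $\mathbf b(t,0)=0$, and the matrix $\mathbb A_{kj}(t,0)=\rho_{\cS}\int\chi_0\,\varrho_j(\Theta)\cdot\varrho_k(\Theta)$ is positive definite.

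We say that $q$ is \emph{allowed} if, at all times, $\mathbb A(t,q(t))$ is invertible and $\Theta\oplus q$ is a diffeomorphism of $\overline{B_0}$ onto $\Theta(\overline{B_0},t)$. This condition is open for the uniform norm, and it holds for $q=0$. If $q$ is allowed, then $\Theta\oplus q$ is a motion which drives the same flows as $\Theta$. If moreover
\begin{equation}\label{ode}
\cQ(q)=\cD[\Theta,u,p],\qquad q(0)=0,
\end{equation}
then $q'(0)=0$ and $\cD[\Theta\oplus q,u,p]=0$. Note that \eqref{ode} is an ordinary differential equation, whose solutions are of class $H^2$ when the defect is of class $H^1$.

\subsection{The initial phase}
On some interval $[0,t_*]$, the rigid motion $\bar X(y,t)=th_1+e^{t\mathbb S(\omega_0)}y$ drives a flow $(\bar u,\bar p)$ starting from $u_0$, by Proposition \ref{wp}. Let $\bar\varrho$ be the Eulerian velocity of $\bar X$.

We extend $\bar u$ to the solid as follows. In the frame of the solid, we apply to $\bar u-\bar\varrho$ an extension operator which is bounded on all Sobolev spaces, cut off so that the result vanishes near $\overline{B_1}$. Its divergence is supported in $\overline{\cS}\setminus B_1$ and has zero mean. We remove it with $\cB_{\cS\setminus\overline{B_1}}$ and add $\bar\varrho$ back. This gives a divergence-free extension $\bar V$ of $\bar u$ to $\cO$, which is smooth for $t>0$, bounded in $\bH^1(\cO)$ on $[0,t_*]$, and equal to $\bar\varrho$ on $\bar X(B_1\cup\p\cS,t)$. Let $\bar P$ be an extension of $\bar p$ which is smooth for $t>0$.

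Let $0<\tau\leq\min(1,t_*/5,T/10)$. Let $\theta_0$ be a smooth function of time with values in $[0,1]$, equal to $0$ near $0$ and to $1$ for $t\geq\tau/2$. Let $\bar\Theta$ be the flow of $\bar\varrho+\theta_0(\bar V-\bar\varrho)$ on $\overline{\cS}\times[0,5\tau]$. It is a smooth motion with Jacobian $1$. It equals $\bar X$ on $B_1\cup\p\cS$, so it drives $(\bar u,\bar p)$. Its defect is bounded independently of $\tau$. For $\tau$ small, the corresponding solution $\bar q$ of \eqref{ode} therefore exists on $[0,5\tau]$, with $|\bar q|\leq C\tau$, and every function with this bound is allowed.

We fix such a $\tau$. A state of rest can be maintained, so we may assume from now on that $T=10\tau$.

\subsection{Stopping the fluid and moving the solid}
Choose times $4\tau<t_1<t_2<t_3<t_4<5\tau$. Lemma \ref{moser} gives a volume-preserving diffeomorphism $\Phi_\tau$ of $\overline{\cO}$ which extends $\bar\Theta(\cdot,\tau)$. We define a pair $(V,P)$, and diffeomorphisms $\Phi_t$ with $\p_t\Phi_t=V\circ\Phi_t$ for $t\geq\tau$, as follows.
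\begin{itemize}
\item For $t\leq t_2$, $(V,P)$ is the product of $(\bar V,\bar P)$ with a smooth function of time, equal to $1$ on $[0,t_1]$ and to $0$ near $t_2$.
\item On $[t_2,t_3]$, $P=0$ and $V$ is the field of Lemma \ref{moser} which carries $\Phi_{t_2}|_{\overline{\cS}}$ to $X_T$.
\item For $t\geq t_3$, $V=0$ and $P=0$.
\end{itemize}
Let $\Theta$ be the smooth motion equal to $\bar\Theta$ for $t\leq\tau$ and to $\Phi_t|_{\overline{\cS}}$ for $t\geq\tau$. It equals $\bar\Theta$ up to time $t_1$. All the motions to which we apply $\oplus$ below coincide with $\Theta$ on $B_0$, so the operator $\cQ$ is now fixed.

\subsection{The parameters}
Let $\mu=(\mu_1,\mu_2,\mu_3)\in\R^6\times\R^6\times\R^3$ range over a small closed ball centered at $0$. These parameters will adjust the final values of $q$, of the defect and of the rotation.

Let $\tilde q^\mu$ solve $\cQ(\tilde q^\mu)=\mu_2$ on $[t_4,T]$, with $\tilde q^\mu(T)=\mu_1$. It is smooth in $\mu$ and vanishes for $\mu=0$. We set $q^\mu=\theta_1\bar q+\theta_2\tilde q^\mu$, where the cut-off function $\theta_1$ decreases from $1$ to $0$ within $(4\tau,t_1)$, and $\theta_2$ increases from $0$ to $1$ within $(t_4,5\tau)$. Then $q^\mu$ is allowed.

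On $[t_3,t_4]$ we have $\Theta\oplus q^\mu=X_T$, and we use this interval to adjust $\bR$. Choose $\chi_1\in C_c^\infty(B_0')$ with $\int\chi_1=0$, $\int\chi_1X_T=0$ and $\rho_{\mathcal S}\int\chi_1^2=1$. For a small vector $\zeta(t)$, the mapping $X_T+\chi_1\zeta$ is a motion, and \eqref{gauge} gives
\[
h=h_T,\qquad I=I_T+|\zeta|^2\,\mathrm I_{\R^3}-\zeta\otimes\zeta,\qquad I\omega=\zeta\wedge\zeta',
\]
where $I_T$ is the inertia matrix of $X_T$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be its principal axes and $I_1,I_2,I_3$ its eigenvalues. If $\zeta$ stays orthogonal to $\mathbf e_j$, with polar angle $\phi$, then
\[
\omega=\frac{|\zeta|^2\phi'}{I_j+|\zeta|^2}\,\mathbf e_j .
\]
Let $\zeta$ leave $0$ radially, run along a fixed small circle through any angle, and return radially. Such a loop multiplies $\bR$ on the left by an arbitrary rotation about $\mathbf e_j$, and these rotations generate $SO(3)$. The rotation $\bR[\Theta\oplus q^\mu](t_3)$ does not depend on $\mu$. By concatenating finitely many loops we obtain $\zeta^\mu$, supported in $(t_3,t_4)$ and smooth in $(t,\mu_3)$, such that the motion $\Theta^\mu=\Theta+\chi_1\zeta^\mu$ satisfies
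\[
\bR[\Theta^\mu\oplus q^\mu](t_4)=e^{\mu_{3,1}\mathbb S(\mathbf e_1)}e^{\mu_{3,2}\mathbb S(\mathbf e_2)}e^{\mu_{3,3}\mathbb S(\mathbf e_3)}\bR_T .
\]
Between $t_4$ and $T$ this rotation is multiplied on the left by a smooth function of $(\mu_1,\mu_2)$, equal to the identity at $0$. Identifying skew-symmetric matrices with vectors, we conclude that
\begin{equation}\label{G}
\mathcal G(\mu)=\Big(\mu_1,\ \mu_2,\ \log\big(\bR[\Theta^\mu\oplus q^\mu](T)\,\bR_T^{-1}\big)\Big)
\end{equation}
vanishes at $0$ and is a local diffeomorphism there.

\subsection{Prescribing the defect}
The difference $\cQ(q^\mu)-\cD[\Theta^\mu,V,P]$ is zero on $[0,4\tau]$ and constant on $[5\tau,T]$. Its derivative $c^\mu(t)\in\R^6$ is therefore supported in $[4\tau,5\tau]$, and it is smooth in $(t,\mu)$. Take the pairs $(Z_k,P_k)$ of Lemma \ref{stress}, supported in a neighborhood of $\p\cO$ that the motion $\Theta$ never meets, and set
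\[
(V^\mu,P^\mu)=(V,P)+\sum_kc_k^\mu(t)\,(Z_k,P_k).
\]
By \eqref{defect} and Lemma \ref{stress},
\begin{equation}\label{refdefect}
\cD[\Theta^\mu,V^\mu,P^\mu]=\cQ(q^\mu).
\end{equation}
Let $\Phi^\mu_t$ be the flow of $V^\mu$ with $\Phi^\mu_\tau=\Phi_\tau$. It preserves volume and equals $\Phi_t$ on $\overline{\cS}$. The residual
\[
f^\mu=\p_tV^\mu+(V^\mu\cdot\nabla)V^\mu-\nu\Delta V^\mu+\nabla P^\mu
\]
is smooth on $\overline{\cO}\times[\tau,T]$ and satisfies
\begin{equation}\label{resid}
f^\mu=0\ \text{ on }\p\cO,\qquad f^\mu=0\ \text{ in }\Phi^\mu_t(\cF)\text{ for }t\leq4\tau,\qquad f^\mu=V^\mu=0\ \text{ for }t\geq5\tau .
\end{equation}
For the first property, note that $V^\mu=0$ on $\p\cO$, so that $f^\mu=-\nu\Delta V^\mu+\nabla P^\mu$ there. This expression is linear. It vanishes on $\p\cO$ for $(\bar V,\bar P)$, for each $(Z_k,P_k)$, and for the compactly supported field used on $[t_2,t_3]$.

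\section{A fixed point method}\label{secfix}
\subsection{Back to the nonlinear system}
Let $s(t)\in[0,1]$ be smooth, equal to $0$ outside $(2\tau,8\tau)$ and to $1$ on $[3\tau,7\tau]$. We define a smooth motion by $\Theta^{\mu,\delta}=\Theta$ on $[0,\tau]$ and
\begin{equation}\label{motion}
\Theta^{\mu,\delta}(\cdot,t)=\Phi_t^\mu\circ E_{s(t)}+\chi_1\zeta^\mu(t),\qquad\tau\leq t\leq9\tau .
\end{equation}
Thus the solid spreads during $[2\tau,3\tau]$, drives the fluid during $[4\tau,5\tau]$, and retracts during $[7\tau,8\tau]$. On $[8\tau,9\tau]$ the motion equals $X_T$. The fluid domain $\cF(t)=\Phi^\mu_t(E_{s(t)}(\cF))$ is transported by
\[
v=V^\mu+\tilde e,\qquad\text{where}\quad\tilde e(\Phi^\mu_t(x),t)=s'(t)\,\nabla\Phi^\mu_t(x)\,e(x,s(t)),
\]
and $\dv v=0$ in $\cF(t)$. In this section the constants are independent of $\delta$ and $\mu$.

\subsection{Statement}
\begin{theorem}\label{thfix}
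There are a motion $X$ on $[0,T]$, with $X(y,0)=y$ and $\p_tX(y,0)=h_1+\omega_0\wedge y$, and a flow $(u,p)$ driven by $X$ and starting from $u_0$, such that $\cD[X,u,p]=0$ and
\[
u(\cdot,T)=0,\qquad X(\cdot,T)=X_T,\qquad\p_tX(\cdot,T)=0,\qquad\bR[X](T)=\bR_T .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thfix}}
\subsubsection{Preliminary estimates}
The next lemma applies to any smooth field $v$ on $\overline{\cO}$ and any smooth domains $\cF(t)\subset\cO$ transported by $v$, with $\dv v=0$ in $\cF(t)$. We write $D_t=\p_t+v\cdot\nabla$ and
\[
|g|_*=\sup\Big\{\int_{\cF(t)}|g||\phi|\ :\ \phi\in\bH_0^1(\cF(t)),\ \|\nabla\phi\|_2\leq1\Big\}\leq C\|g\|_{L^2(\cF(t))}.
\]
We suppose that, for some smooth $P$, $g$ and $H$,
\begin{equation}\label{approx}
D_tv-\nu\Delta v+\nabla P=g-\dv H\quad\text{in }\cF(t),
\end{equation}
and we consider the following bounds, where $K\geq1$:
\begin{gather}
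\|v\|_\infty+\|\nabla v\|_2\leq C_0,\qquad|g|_*+\|H\|_2\leq\eta,\label{hyp1}\\
\|\nabla v\|_\infty+\|\p\nabla v\|_3\leq K,\qquad|D_tg|_*+\|D_tH\|_2\leq K\eta.\label{hyp2}
\end{gather}

\begin{lemma}\label{stab}
Let $(u,p)$ be a smooth solution of \eqref{ns} with $u=v$ on $\p\cF(t)$, and let $w=u-v$. There are constants $c_0,C>0$, depending only on $\cO$, $\nu$, $C_0$ and $\tau$, with the following properties.
\begin{enumerate}
\item[(a)] At every time when \eqref{hyp1} holds, $\ \frac{\mathrm d}{\mathrm dt}\|w\|_2^2+\nu\|\nabla w\|_2^2\leq C(\|w\|_2^2+\eta^2)$.
\item[(b)] Assume that \eqref{hyp1}, \eqref{hyp2} and $\|w\|_3\leq c_0$ hold on $[t-\tau,t]$, and that $\int_{t-\tau}^t\|\nabla w\|_2^2\leq\eta^2$. Then $\|\nabla w(t)\|_2^2\leq CK\eta^2$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{appB}. In our situation \eqref{approx} holds with $P=P^\mu$ and
\[
g=f^\mu+D_t\tilde e+(\tilde e\cdot\nabla)V^\mu,\qquad H=\nu\nabla\tilde e .
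\]
The mappings $\Phi^\mu_t$ and their inverses are bounded in every $C^k$, and $d\circ\Phi_t^\mu$ is comparable to $d$. So $\tilde e$ satisfies the bounds given for $e$ in Proposition \ref{spread}, and property (iv) holds in $\cF(t)$ for $3\tau\leq t\leq7\tau$. We claim that \eqref{hyp1}--\eqref{hyp2} hold with a fixed $C_0$ and
\begin{align}
K&=C\ell^{-9},&\eta&=C\ell^{5/2}&&\text{on }[\tau,4\tau]\cup[5\tau,9\tau],\label{r1}\\
K&=C,&\eta&=C\delta^{5/2}&&\text{on }[3\tau,7\tau],\label{r2}\\
K&=1,&\eta&=0&&\text{on }[5\tau,7\tau]\cup[8\tau,9\tau].\label{r3}
\end{align}

For \eqref{r1}, the function $f^\mu\circ\Phi_t^\mu$ is Lipschitz and vanishes on $\cF$ by \eqref{resid}. Since $E_s$ preserves volume on $\cF$,
\[
\|f^\mu\|_{L^2(\cF(t))}\leq C\|E_{s(t)}-\Id\|_2\leq C\ell^{5/2}.
\]
The other terms of $g$ and $H$ are bounded by (ii). The bounds \eqref{hyp2} follow from (ii), (iii) and
\[
|D_tg|+|D_tH|\leq C\big(1+|\p\tilde e|^2+|\p^2\tilde e|\big).
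\]
For \eqref{r2}, we have $\tilde e=0$ and $g=f^\mu$. Both $f^\mu$ and $D_tf^\mu$ vanish on $\p\cO$, so they are bounded by $Cd$, and we apply (iv). For \eqref{r3}, we have $v=0$, $g=0$ and $H=0$.

\subsubsection{Existence of the flow}\label{secexist}
Let $(u,p)$ be the maximal flow driven by $\Theta^{\mu,\delta}$ and starting from $u_0$. It equals $(\bar u,\bar p)$ up to time $2\tau$, so $w=u-v$ vanishes on $[\tau,2\tau]$. For an interval $J$, intersected with the interval of existence, let $\mathcal E(J)=\sup_J\|w\|_2^2+\int_J\|\nabla w\|_2^2$. Lemma \ref{stab}(a) with \eqref{r1} and \eqref{r2} gives
\begin{equation}\label{en1}
\mathcal E([\tau,4\tau])\leq C\ell^5,\qquad\mathcal E([\tau,7\tau])\leq C\delta^5 .
\end{equation}
On $[5\tau,7\tau]$, \eqref{r3} and (iv) give $\frac{\mathrm d}{\mathrm dt}\|w\|_2^2\leq-c\delta^{-2}\|w\|_2^2$ with $c>0$, for $\delta$ small. Hence $\|w(6\tau)\|_2^2\leq Ce^{-c\tau/\delta^2}\leq C\ell^5$. Using \eqref{r1} again we get
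\begin{equation}\label{en2}
\mathcal E([6\tau,9\tau])\leq C\ell^5 .
\end{equation}

Let $t\geq2\tau$ be such that $\|w\|_3\leq c_0$ on $[\tau,t]$. The interval $[t-\tau,t]$ lies in $[\tau,4\tau]$, in $[6\tau,9\tau]$ or in $[3\tau,7\tau]$. We apply Lemma \ref{stab}(b), with \eqref{r1} in the first two cases and \eqref{r2} in the third, after enlarging the constant in $\eta$. This gives
\[
\|w(t)\|_3^4\leq C\|w(t)\|_2^2\|\nabla w(t)\|_2^2\leq CK\eta^4\leq C(\ell+\delta^{10}).
\]
For $\delta$ small the right-hand side is less than $c_0^4/2$. By continuity, $\|w\|_3\leq c_0$ on the whole interval of existence after time $\tau$. So $\|\nabla w\|_2$ is bounded there, and the flow exists on $[0,9\tau]$ by Proposition \ref{wp}. Finally, Lemma \ref{stab}(b) on $[8\tau,9\tau]$, with $K=1$ and $\eta=C\ell^{5/2}$, gives
\begin{equation}\label{small}
\|\nabla u(9\tau)\|_2\leq C\ell^{5/2}.
\end{equation}

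At time $9\tau$ the solid is $X_T(\cS)$, whatever $\delta$ and $\mu$. For $\delta$ small we can thus apply Proposition \ref{local} to this solid, with $B=X_T(B_1)$ and $u_1=u(9\tau)$. We set $\Theta^{\mu,\delta}(\cdot,t)=\Lambda(X_T,t-9\tau)$ on $[9\tau,T]$. We obtain a motion and a flow on $[0,T]$, with $u=0$, $\Theta^{\mu,\delta}=X_T$ and $\p_t\Theta^{\mu,\delta}=0$ at time $T$.

Let $\cD^{\mu,\delta}$ be their defect. For fixed $\delta$, Propositions \ref{wp} and \ref{local} show that $\Theta^{\mu,\delta}\in C^1([0,T];\bL^2(\cS))$ and $\cD^{\mu,\delta}\in C([0,T])$ depend continuously on $\mu$.

\subsubsection{Convergence of the defect}
We claim that, as $\delta\to0$ and uniformly in $\mu$,
\begin{equation}\label{conv}
\Theta^{\mu,\delta}\to\Theta^\mu\ \text{ in }C^1([0,T];\bL^2(\cS)),\qquad\cD^{\mu,\delta}\to\cQ(q^\mu)\ \text{ in }C([0,T]).
\end{equation}
On $[0,2\tau]$ both sides agree. On $[9\tau,T]$ the limits are constant in time, and the variations of the left-hand sides tend to zero, by \eqref{small} and the continuity at $0$ in Proposition \ref{local}. It remains to treat $[2\tau,9\tau]$.

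There the first convergence follows from \eqref{motion} and (ii), and it implies the convergence of $\cM$. By \eqref{en1}, \eqref{en2} and (ii),
\begin{equation}\label{close}
\sup_t\|u-V^\mu\|^2_{L^2(\cF(t))}+\int\|\nabla(u-V^\mu)\|_{L^2(\cF(t))}^2\dd t\leq C\delta^5 .
\end{equation}
Moreover $\int_{\cF(t)}V^\mu\cdot\varrho_k=\int_{\cF}(V^\mu\cdot\varrho_k)\circ\Phi_t^\mu\circ E_{s(t)}$. Hence $\int_{\cF(t)}u\cdot\varrho_k$ converges uniformly to $\int_{\Phi^\mu_t(\cF)}V^\mu\cdot\varrho_k$.

In view of \eqref{refdefect}, only the stress on $\p\cO$ is left. By (i), the solid never meets a layer $\{d<c\delta\}$ with $c>0$ fixed. By cutting off a vector potential of $\varrho_k$ we obtain a divergence-free field $\varphi$, supported in this layer and equal to $\varrho_k$ near $\p\cO$, with $|\varphi|\leq C\delta^{-1}$ and $|\nabla\varphi|\leq C\delta^{-2}$. In particular $\|\varphi\|_{\bH^1}\leq C\delta^{-3/2}$. Testing \eqref{ns} with $\varphi$ gives
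\[
\int_{\p\cO}\sigma(u,p)n\cdot\varrho_k=\frac{\mathrm d}{\mathrm dt}\int u\cdot\varphi+\int\big(2\nu D(u)-u\otimes u\big):\nabla\varphi .
\]
The same identity holds for $(V^\mu,P^\mu)$, with the additional term $-\int f^\mu\cdot\varphi$. This term is $O(\delta)$, because $|f^\mu|\leq Cd$. Subtracting and using \eqref{close}, we obtain
\[
\Big|\int_{2\tau}^t\!\int_{\p\cO}\sigma(u-V^\mu,p-P^\mu)n\cdot\varrho_k\Big|\leq C\big(\delta^{5/2}\delta^{-3/2}+\delta^5\delta^{-2}+\delta\big)\leq C\delta .
\]
This proves \eqref{conv}.

\subsubsection{The fixed point}
The motion $\Theta^{\mu,\delta}$ equals $\Theta$ on $B_0$. By \eqref{conv} and continuous dependence for differential equations, for $\delta$ small the problem
\[
\cQ(q)=\cD^{\mu,\delta},\qquad q(0)=0
\]
has an allowed solution $q^{\mu,\delta}$ on $[0,T]$. It is continuous in $\mu$, and it converges to $q^\mu$ in $C^1$, uniformly in $\mu$. By section \ref{secabs}, the motion $X^{\mu,\delta}=\Theta^{\mu,\delta}\oplus q^{\mu,\delta}$ has zero defect and the required initial values. It converges to $\Theta^\mu\oplus q^\mu$ in $C^1([0,T];\bL^2(\cS))$, so the rotations defined by \eqref{gauge} converge too. The continuous mapping
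\[
\mathcal G_\delta(\mu)=\Big(q^{\mu,\delta}(T),\ \cD^{\mu,\delta}(T),\ \log\big(\bR[X^{\mu,\delta}](T)\,\bR_T^{-1}\big)\Big)
\]
therefore converges uniformly to the mapping $\mathcal G$ of \eqref{G}.

Fix a closed ball centered at $0$ on which the local inverse $\mathcal G^{-1}$ is defined. For $\delta$ small, $\Id-\mathcal G_\delta\circ\mathcal G^{-1}$ maps this ball into itself. By Brouwer's theorem it has a fixed point, which yields $\mu$ with $\mathcal G_\delta(\mu)=0$. For this $\mu$, both $q^{\mu,\delta}$ and $\cQ(q^{\mu,\delta})$ vanish at time $T$, and hence so does $(q^{\mu,\delta})'$. The motion $X=X^{\mu,\delta}$ has all the required properties. \qed

\section{Conclusion}\label{secconc}
\begin{proof}[Proof of Theorem \ref{main} in dimension 3]
Let $X$ and $(u,p)$ be given by Theorem \ref{thfix}. By Lemma \ref{lemdefect}, the associated deformation $X^*$ satisfies {\bf H1}--{\bf H4}, and \eqref{ns}--\eqref{split} hold on $[0,T]$. At time $T$ we have $X=X_T$ and $\int_{\cS}X_T^*=0$, so $h=h_T$. Since $\bR(T)=\bR_T$, we also have $X^*(\cdot,T)=X^*_T$. Since $\p_tX(\cdot,T)=0$, the quantities $h'$, $\omega$ and $\p_tX^*$ vanish at time $T$, as does $u$. We can therefore extend the control and the solution by the state of rest, with $p=0$, without loss of regularity.
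\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in dimension 2]
There are now three rigid fields and one axis of rotation, so $\mu\in\R^3\times\R^3\times\R$. Vector potentials are replaced by stream functions. Apart from this, only Proposition \ref{spread} and the use of Lemma \ref{stab}(b) have to be changed.

We prove Proposition \ref{spread} without (iii), using only the transport step. Let $\beta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $\ell=\delta^{20}$ as before, and $r$ to be chosen, we set
\[
e=\sum_i\nabla^\perp\Big(\beta\Big(\frac{\log|x-z_i|}{\log r}\Big)\psi_i\Big),
\]
where $\psi_i$ is the affine function with $\psi_i(z_i)=0$ and $\nabla^\perp\psi_i=z_i'$. The $i$-th term is supported in $\overline B(z_i,r)$ and equals $z_i'$ on $B(z_i,r^2)$. The set of forbidden shifts and the set $\mathcal T$ have measure at most $CNr$. We have $|e|\leq C$ and $\|\p e\|_2^2\leq CN/|\log r|$. So (i) and (ii) hold if $r$ is small enough in terms of $\delta$.

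The open set $E_1(\cS)$ is connected and contains $x_i$ and $B_1$. It therefore meets every circle centered at $x_i$ with radius less than $\ell$. The Poincar\'e inequality on these circles gives $\|\phi\|_{L^2(B(x_i,\ell))}\leq C\ell\|\nabla\phi\|_{L^2(B(x_i,\ell))}$. These discs cover the squares $Q_i$ with bounded overlap, and \eqref{bulk} and (iv) follow as before.

In section \ref{secexist}, the flow exists on $[0,9\tau]$ by Proposition \ref{wp}. The estimates \eqref{en1} and \eqref{en2} use only Lemma \ref{stab}(a) and \eqref{hyp1}, which do not need (iii). On $[8\tau,9\tau]$ the fluid domain is fixed and independent of $\delta$ and $\mu$. By \eqref{en2}, $\|\nabla u\|_2\leq C\ell^{5/2}$ at some time of this interval. For small solutions in a fixed domain this norm is nonincreasing, which gives \eqref{small}. The rest of the proof is unchanged.
\end{proof}

\appendix
\section{Two constructions of divergence-free fields}
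The first lemma is an application of Moser's method \cite{Moser}.

\begin{lemma}\label{moser}
Let $X_0$ and $X_1$ be smooth embeddings of $\overline{\cS}$ in $\cO$, with Jacobian $1$, both isotopic to the inclusion. There is a smooth divergence-free field, compactly supported in $\cO\times(0,1)$, whose flow at time $1$ carries $X_0$ to $X_1$.
\end{lemma}

\begin{proof}
By the isotopy extension theorem there is a smooth isotopy $\Psi_s$ of $\cO$ with $\Psi_0=\Id$ and $\Psi_1\circ X_0=X_1$, supported in a compact subset of $\cO'=\{d>\epsilon\}$. We take $\epsilon$ so small that $\cO'$ is smooth and contains $X_0(\overline{\cS})$, and that $\cO'\setminus X_0(\overline{\cS})$ is connected.

Let $\Psi$ be a diffeomorphism with Jacobian $J>0$, let $\dv b=1-J$, and let $J_\theta=1-\theta+\theta J$. The flow $M_\theta$ of $b/J_\theta$ satisfies $J_\theta(M_\theta)\det\nabla M_\theta=1$, by the continuity equation. So $\Psi\circ M_1$ has Jacobian $1$.

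We first apply this to $\Psi_1$, with $b=\cB_{\cO'\setminus X_0(\overline{\cS})}(1-J)$. This is possible because $1-J$ vanishes on $X_0(\overline{\cS})$ and has zero mean. The flow $M_\theta$ fixes $X_0(\overline{\cS})$ pointwise. Replacing $\Psi_s$ by $\Psi_s\circ M_s$, we may thus assume that $\Psi_1$ preserves volume. We then apply the same correction to each $\Psi_s$, using $\cB_{\cO'}$. It is smooth in $s$, and trivial for $s=0$ and $s=1$. After a change of time, the generator of the resulting isotopy is the required field.
\end{proof}

\begin{lemma}\label{stress}
There are smooth pairs $(Z_k,P_k)$, $1\leq k\leq6$, supported in any given neighborhood of $\p\cO$ in $\overline{\cO}$, such that $\dv Z_k=0$ in $\cO$,
\[
Z_k=0\quad\text{and}\quad\nu\Delta Z_k=\nabla P_k\quad\text{on }\p\cO,
\]
and, for all $j$,
\[
\int_{\cO}Z_k\cdot\varrho_j=0,\qquad\int_{\p\cO}\sigma(Z_k,P_k)n\cdot\varrho_j=\mathbf 1_{j=k}.
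\]
\end{lemma}

\begin{proof}
Let $\mathbf t$ be a smooth tangent field on $\p\cO$. Take $Z=\curl\mathbf A$, where $\mathbf A$ is supported in a thin collar of $\p\cO$ and equals $d^2\mathbf A_2+d^3\mathbf A_3$ near $\p\cO$. On $\p\cO$ we have $\nabla d=-n$, so that $Z=0$ and $2\nu D(Z)n=2\nu\,n\wedge\mathbf A_2$. We choose $\mathbf A_2$ so that this equals $\mathbf t$. The contribution of $\mathbf A_3$ to $\Delta Z$ on $\p\cO$ is $-6\,n\wedge\mathbf A_3$. We choose $\mathbf A_3$ so that $\Delta Z$ is normal on $\p\cO$. Then $P=\nu\,d\,(\Delta Z\cdot\nabla d)$ satisfies $\nabla P=\nu\Delta Z$ and $\sigma(Z,P)n=\mathbf t$ on $\p\cO$. By modifying $\mathbf A$ away from $\p\cO$ we also arrange that $\int\mathbf A=0$. Since $\curl\varrho_j$ is constant, $\int Z\cdot\varrho_j=\int\mathbf A\cdot\curl\varrho_j=0$.

It remains to show that $\mathbf t\mapsto(\int_{\p\cO}\mathbf t\cdot\varrho_j)_j$ is onto. Otherwise some nonzero rigid field $\varrho$ would be normal on all of $\p\cO$. Then $\int_{\cO}\curl\varrho=\int_{\p\cO}n\wedge\varrho=0$, so $\varrho$ would be constant. This is impossible, since $n$ takes every direction.
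\end{proof}

\section{Proof of the estimates in a moving domain}\label{appB}
We prove Lemma \ref{stab}. Integrals are over $\cF(t)$, and $\frac{\mathrm d}{\mathrm dt}\int F=\int D_tF$. The only property of the domain that enters the constants is the inequality $\|\phi\|_6\leq C_S\|\nabla\phi\|_2$, valid in $\bH_0^1(\cO)$.

Let $G=\nabla v$, so that $G\phi=(\phi\cdot\nabla)v$, and introduce the Lie derivative
\[
z=D_tw-Gw .
\]
It vanishes on $\p\cF(t)$, because $w$ does and the boundary moves with $v$. It is divergence-free, because $v$ and $w$ are. Thus $z\in\bV(\cF(t))$. Subtracting \eqref{approx} from \eqref{ns}, we get for all $\phi\in\bV(\cF(t))$
\begin{equation}\label{weak}
\int z\cdot\phi+\nu\int\nabla w:\nabla\phi=-\int(2Gw+g)\cdot\phi+\int(w\otimes w-H):\nabla\phi .
\end{equation}
For $\phi,\psi\in\bV(\cF(t))$, an integration by parts gives
\begin{equation}\label{ibp}
\Big|\int G\psi\cdot\phi\Big|=\Big|\int(\psi\cdot\nabla)\phi\cdot v\Big|\leq C_0\|\psi\|_2\|\nabla\phi\|_2 .
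\end{equation}

\smallskip\noindent\emph{Proof of (a).}
Taking $\phi=w$ in \eqref{weak} gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|w\|_2^2+\nu\|\nabla w\|_2^2=-\int(Gw+g)\cdot w-\int H:\nabla w\leq(C_0\|w\|_2+\eta)\|\nabla w\|_2,
\]
and we conclude by Young's inequality.

\smallskip\noindent\emph{Proof of (b).}
Let $c_0=\nu/(4C_S)$ and $Y=\|\nabla w\|_2+\eta$. We have $\|w\otimes w\|_2\leq\|w\|_3\|w\|_6\leq CY$. Taking $\phi=z$ in \eqref{weak} therefore gives
\begin{equation}\label{zneg}
\|z\|_2^2\leq CY\|\nabla z\|_2 .
\end{equation}
Set $\cL\phi=\nabla(G\phi)-\nabla\phi\,G$. For $\phi\in\bH_0^1(\cF(t))$, \eqref{hyp2} gives
\[
\|\cL\phi\|_2\leq\|\nabla G\|_3\|\phi\|_6+2\|G\|_\infty\|\nabla\phi\|_2\leq CK\|\nabla\phi\|_2 .
\]
We have $D_t\nabla w=\nabla z+\cL w$. Let $\phi$ be a smooth test field which is pushed forward by the flow of $v$. It stays in $\bV(\cF(t))$, and $D_t\phi=G\phi$, $D_t\nabla\phi=\cL\phi$. We differentiate \eqref{weak} in time, and then choose $\phi$ equal to $z$ at the time under consideration. This yields
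\begin{align*}
\frac12\frac{\mathrm d}{\mathrm dt}\|z\|_2^2+\nu\|\nabla z\|_2^2
={}&-3\int Gz\cdot z+\int(z\otimes w+w\otimes z):\nabla z\\
&-\nu\int(\cL w:\nabla z+\nabla w:\cL z)-2\int\big((D_tG+G^2)w\cdot z+Gw\cdot Gz\big)\\
&-\int(D_tg\cdot z+g\cdot Gz)-\int(D_tH:\nabla z+H:\cL z)\\
&+\int(Gw\otimes w+w\otimes Gw):\nabla z+\int(w\otimes w):\cL z .
\end{align*}
The first term on the right is at most $3C_0\|z\|_2\|\nabla z\|_2\leq CY^{1/2}\|\nabla z\|_2^{3/2}$, by \eqref{ibp} and \eqref{zneg}. The second is at most $2\|w\|_3\|z\|_6\|\nabla z\|_2\leq\frac\nu2\|\nabla z\|_2^2$. Every other term is at most $CKY\|\nabla z\|_2$. For the terms containing $D_tG$ or two factors $G$, this follows from the $L^6$ bounds on $w$ and $z$ and from
\[
\|D_tG\|_{3/2}+\big\||G|^2\big\|_{3/2}\leq C\|\p G\|_3+C\|G\|_\infty\|G\|_2\leq CK .
\]
For the remaining ones it follows directly from \eqref{hyp1}, \eqref{hyp2} and the bounds on $\cL$ and $w\otimes w$. Young's inequality now gives
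\[
\frac{\mathrm d}{\mathrm dt}\|z\|_2^2+\frac\nu2\|\nabla z\|_2^2\leq CK^2Y^2 .
\]
Translate time so that the interval is $[0,\tau]$, and note that $\int_0^\tau Y^2\leq C\eta^2$. We multiply by $t^2$, integrate and use \eqref{zneg}:
\[
\frac\nu2\int_0^\tau t^2\|\nabla z\|_2^2\leq CK^2\eta^2+2\int_0^\tau t\|z\|_2^2\leq CK^2\eta^2+C\eta\Big(\int_0^\tau t^2\|\nabla z\|_2^2\Big)^{1/2}.
\]
Hence $\int_0^\tau t^2\|\nabla z\|_2^2\leq CK^2\eta^2$. Finally
\[
\tau\|\nabla w(\tau)\|_2^2=\int_0^\tau\Big(\|\nabla w\|_2^2+2t\int\nabla w:(\nabla z+\cL w)\Big)\dd t\leq CK\eta^2,
\]
which is (b). \qed

\end{document}
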